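\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[Free Variables with Arbitrary Distributions]{Matricial Polynomials in Free Random Variables with Arbitrary Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the distribution of small singular values of a matrix over a free product of tracial $*$-algebras, from above and from below, in terms of matrices over the factors. Consequently, integrability of the logarithm against spectral measures, which Shlyakhtenko and Skoufranis proved for free semicircular variables, holds for a free product exactly when it holds for each factor. The same is true of positivity of Novikov--Shubin invariants, of the Atiyah Property, and of algebraicity of Cauchy transforms. For matricial polynomials in free self-adjoint variables we find the optimal local H\"older exponent in the non-atomic case. When the variables have finitely many atoms, we give necessary and sufficient conditions for H\"older continuity and for finite logarithmic energy.
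\end{abstract}

\maketitle

\section{Introduction}

Shlyakhtenko and Skoufranis \cite[Theorem 1.1]{SS} collected a list of properties of the distribution $\mu$ of a matricial polynomial in freely independent random variables. The masses of the atoms of $\mu$ are restricted by those of the variables. If the variables are semicircular or Haar unitaries, then the Cauchy transform of $\mu$ is algebraic, and $\ln|t|$ is integrable against $\mu$ once the atom at zero is removed. In this paper we determine exactly when these conclusions hold. They hold for a free family if and only if they hold for each of its members, and the members may be arbitrary algebras.

For a rectangular matrix $A$ over a tracial von Neumann algebra, let $N_A(\epsilon)$ be the non-normalized trace of the spectral projection of $|A|$ for the interval $(0,\epsilon]$.

\begin{thm}\label{main}
Let $\A_1,\ldots,\A_n$ be unital $*$-subalgebras of a tracial von Neumann algebra that are freely independent or, more generally, free with amalgamation over a common finite-dimensional unital $*$-subalgebra $\mathcal B$. Let $\A$ be the algebra they generate. Then
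\begin{enumerate}
\item for every matrix $A$ over $\A$ there are matrices $B_j$ over $\A_j$ and constants $C,K>0$ such that, for all small $\epsilon>0$,
\[
N_A(\epsilon^K)\le \epsilon+2\sum_{j=1}^nN_{B_j}(\epsilon)
\quad\text{and}\quad
\sum_{j=1}^nN_{B_j}(\epsilon)\le CN_A(C\epsilon).
\]
\end{enumerate}
In particular, each of the following properties holds for $\A$ if and only if it holds for every $\A_j$:
\begin{enumerate}\setcounter{enumi}{1}
\item the distribution $\mu$ of every positive matrix satisfies $\int_{(0,1]}\ln(t)\,d\mu(t)>-\infty$;
\item every matrix has a positive Novikov--Shubin invariant.
\end{enumerate}
The same is true of the following properties:
\begin{enumerate}\setcounter{enumi}{3}
\item the rank of every matrix lies in a given subgroup $\Gamma$ of $\R$;
\item every self-adjoint matrix has an algebraic Cauchy transform.
\end{enumerate}
\end{thm}

For self-adjoint variables we can say more. Write $B(t,\epsilon)=[t-\epsilon,t+\epsilon]$.

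\begin{thm}\label{variables}
Let $X_1,\ldots,X_n$ be bounded, self-adjoint, freely independent random variables with distributions $\mu_j$. Let $A$ be a self-adjoint $\ell\times\ell$ matrix of non-commutative polynomials of degree at most $d$, where $d\ge1$, and let $\mu$ be the distribution of $A(X_1,\ldots,X_n)$. Then
\begin{enumerate}
\item each $\ell\mu(\{t\})$ lies in the group generated by $1$ and the masses of the atoms of the $\mu_j$;
\item if $\int_{s\ne t}\ln|s-t|\,d\mu_j(s)>-\infty$ for every $j$ and every $t\in\R$, then the same holds for $\mu$;
\item if $0<\alpha\le1$ and $\mu_j(B(t,\epsilon))=O(\epsilon^\alpha)$ for every $j$ and every $t\in\R$, then
\[
\mu(B(t,\epsilon)\setminus\{t\})=O(\epsilon^{\alpha/(\ell d)})
\]
for every $t\in\R$, and this exponent is optimal for all $\alpha$, $\ell$, and $d$.
\end{enumerate}
If each $\mu_j$ has finitely many atoms, then so does $\mu$. In this case let $\nu_j$ and $\nu$ be the non-atomic parts of $\mu_j$ and $\mu$. Then
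\begin{enumerate}\setcounter{enumi}{3}
\item if each $\nu_j$ has a H\"older continuous distribution function, so does $\nu$;
\item if $\iint\ln|s-t|\,d\nu_j(s)\,d\nu_j(t)>-\infty$ for each $j$, then the same holds for $\nu$.
\end{enumerate}
\end{thm}

The hypotheses of parts (2), (4), and (5) are necessary for the conclusions to hold for all $A$, since they are the case $A=x_j$.

Our main result is part (1) of Theorem \ref{main}, together with its consequences (2) and (3). These properties were proved for free Haar unitaries by Sauer \cite{Sa} and for semicircular variables in \cite{SS}, in both cases through algebraicity. Anderson \cite{An} showed that algebraicity passes from single free variables to their matricial polynomials, which extends the argument to variables with algebraic Cauchy transforms. In the tracial setting, part (5) of Theorem \ref{main} extends his theorem from single variables to algebras.

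Without algebraicity, polynomial bounds on $N_A$ were obtained for scalar polynomials by Charlesworth and Shlyakhtenko \cite{CS} when there is a dual system, and by Banna and Mai \cite{BM} when the free Fisher information is finite. Mai, Speicher, and Yin \cite{MSY} treated semi-flat linear pencils under the latter assumption. These results do not require freeness, but for free variables their hypotheses force each $\mu_j$ to have a density in $L_3$. The exponents in \cite{BM} are uniform in $t$ and exponentially small in $d$. The exponent in Theorem \ref{variables}(3) is optimal, but we prove it only with a constant that depends on $t$. Part (5) of Theorem \ref{variables} is a matricial form of the question on finite free entropy raised in \cite{SS} and studied in \cite{CS,BM}. We do not know whether parts (4) and (5) of Theorem \ref{variables} extend to arbitrary algebras.

The statements about atoms are by-products of our proof and are close to known results; see \cite{BBL,ACSY} for free variables and \cite{SP,GG} for groups. For normal variables together with their adjoints, parts (1) and (2) of \cite[Theorem 1.1]{SS} need a correction. A non-atomic normal variable $X$ may give any mass $\theta$ to the real line, and then $X-X^*$ has an atom of mass $\theta$. Corollary \ref{normal} identifies the correct group.

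For groups, Theorem \ref{main} has the following consequence.

\begin{cor}\label{groups}
Let $G$ be the fundamental group of a finite graph of groups with finite edge groups. Each of properties (2), (3), and (5) in Theorem \ref{main} holds for $\C G$ if and only if it holds for the group algebra of every vertex group.
\end{cor}

Finiteness of the edge groups, and hence of $\dim\mathcal B$, cannot be dropped. Property (3) holds for $\mathbb Z^2$, but Kotowski and Vir\'ag \cite{KV} showed that it fails for lattices $\mathbb Z^2\rtimes\mathbb Z$ in Sol.

To prove Theorem \ref{main}, we replace $A^*A$ by a sum $H$ of positive matrices over the factors and apply operator-valued subordination to $(H+s)^{-1}$. Subordination was used to study atoms by Belinschi, Bercovici, and Liu \cite{BBL}. The new point is Lemma \ref{gap}: a large gap in the spectrum of the expected resolvent produces a subspace on which the summands nearly have deficient total rank. Such subspaces are analogues of those that compute the inner rank of a pencil \cite{FR}. A maximal chain of them splits the problem into stable pieces, as in the representation theory of quivers \cite{Ki}.

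\section{Small Singular Values over Tracial $*$-Algebras}

In this section we define the properties under study and describe them for a single normal variable. We write $\tau$ for the trace and for its non-normalized extensions to matrices. For a matrix $A$ and $\epsilon\ge0$, put
\[
F_A(\epsilon)=\tau(1_{[0,\epsilon]}(|A|)),\qquad
\rk_\epsilon(A)=\tau(1_{(\epsilon,\infty)}(|A|)),\qquad \rk=\rk_0 .
\]
Thus $N_A(\epsilon)=F_A(\epsilon)-F_A(0)=\rk(A)-\rk_\epsilon(A)$. We also use the smoothed function
\[
\phi_A(\epsilon)=\int_{(0,\infty)}\frac{\epsilon^2}{\epsilon^2+t^2}\,dF_A(t),
\]
which satisfies
\begin{equation}\label{smooth}
N_A(\epsilon)\le2\phi_A(\epsilon)\quad\text{and}\quad
\phi_A(\epsilon^2)\le N_A(\epsilon)+\epsilon^2\rk(A).
\end{equation}

\begin{defn}
A matrix $A$ is of determinant class if
\[
\int_0^1N_A(\epsilon)\,\frac{d\epsilon}{\epsilon}=-\int_{(0,1]}\ln(t)\,dF_A(t)
\]
is finite. It has a positive Novikov--Shubin invariant if $N_A(\epsilon)=O(\epsilon^\alpha)$ for some $\alpha>0$.
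\end{defn}

Property (2) of Theorem \ref{main} says that all matrices are of determinant class. Property (4) is the Atiyah Property with group $\Gamma$ of \cite{SS}.

We use the min-max principle without comment (see \cite[Chapter 2]{Lu}). It states that $F_A(\epsilon)$ is the largest trace of a projection $p$ with $\|Ap\|\le\epsilon$. Moreover $\rk_\epsilon(A)=\rk_\epsilon(A^*)$, and
\[
\rk_{\|U\|\|V\|\epsilon}(UAV)\le\rk_\epsilon(A),\qquad
\rk_{\epsilon+\|A-A'\|}(A)\le\rk_\epsilon(A').
\]

\begin{lem}\label{calculus}
Let $\epsilon,\delta\in(0,1]$.
\begin{enumerate}
\item $F_{AA'}(\epsilon\delta)\le F_A(\epsilon)+F_{A'}(\delta)$.
\item If $q$ is a subprojection of the range projection of $A$, then $N_{qA}\le N_A$.
\item If $A$ is block upper triangular with diagonal blocks $A'$ and $A''$, and $c=(\|A\|+3)^{-1}$, then $\rk_{c\epsilon\delta}(A)\ge\rk_\epsilon(A')+\rk_\delta(A'')$.
\end{enumerate}
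\end{lem}

\begin{proof}
For (1), suppose $\|AA'p\|\le\epsilon\delta$ and let $p'=p\wedge1_{(\delta,\infty)}(|A'|)$. The range projection of $A'p'$ has trace $\tau(p')\ge\tau(p)-F_{A'}(\delta)$, and $A$ has norm at most $\epsilon$ on it.

Part (2) holds because $N_A(\epsilon)$ is the largest trace of a subprojection $p$ of the range projection of $A$ with $\|pA\|\le\epsilon$.

For (3), let $\xi=\xi'\oplus\xi''$ lie in the range of $1_{(\epsilon,\infty)}(|A'|)\oplus1_{(\delta,\infty)}(|A''|)$. Then $\delta\|\xi''\|\le\|A\xi\|$ and $\epsilon\|\xi'\|\le\|A\xi\|+\|A\|\|\xi''\|$. Hence $\epsilon\delta\|\xi\|\le(\|A\|+2)\|A\xi\|$.
\end{proof}

\begin{lem}\label{single}
Let $X$ be normal with distribution $\mu$, and consider the matrices over the unital $*$-algebra generated by $X$. Let $q$ range over the polynomials in $z$ and $\bar z$.
\begin{enumerate}
\item The ranks of these matrices generate the same group as the numbers $\mu(\{q=0\})$.
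\item All of them are of determinant class if and only if $\int_{\{q\ne0\}}\ln|q|\,d\mu>-\infty$ for all $q$.
\item All of them have positive Novikov--Shubin invariants if and only if for each $q$ there is an $\alpha>0$ with $\mu(\{0<|q|\le\epsilon\})=O(\epsilon^\alpha)$.
\end{enumerate}
If $X$ is self-adjoint or unitary, it suffices to take $q=0$ and $q=z-t$ for $t\in\C$.
\end{lem}

\begin{proof}
Let $B$ be a matrix of polynomials with $r$ columns, and let $P_k(z)$ be the sum of the squared moduli of its $k\times k$ minors. Then
\begin{equation}\label{minors}
\rk(B(X))=\sum_{k=1}^r\mu(\{P_k\ne0\}),\qquad P_k(z)\le C\sigma_k(z)^2,
\end{equation}
where $\sigma_k(z)$ is the $k$th largest singular value of $B(z)$ and $z$ lies in a fixed bounded set. Taking $k$ to be the rank of $B(z)$ gives
\[
N_{B(X)}(\epsilon)\le r\sum_{k=1}^r\mu(\{0<P_k\le C\epsilon^2\}).
\]
This proves one direction of each part, and the other follows from the $1\times1$ matrices $q(X)$. On the real line or the unit circle, $|q|$ is a constant multiple of a product of factors $|z-t|$, which gives the last statement.
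\end{proof}

Next we record the form of linearization that we need. Call a matrix $T$ over $\A$ \emph{separated} if each of its rows has all entries in a single $\A_j$. After permuting rows, $T$ is then a column of matrices $T_1,\ldots,T_n$ with $T_j$ over $\A_j$.

\begin{lem}\label{linear}
Let $\A$ be an algebra generated by unital subalgebras $\A_1,\ldots,\A_n$. Every matrix $A$ over $\A$ is a product $C_m\cdots C_1$ of rectangular matrices, each over a single $\A_j$. There are invertible matrices $U,V$ over $\A$ such that $T=U(A\oplus1)V$ is separated.
\end{lem}

\begin{proof}
The matrices admitting such a factorization are closed under products. They are closed under sums because
\[
A+A'=\begin{bmatrix}1&1\end{bmatrix}(A\oplus1)(1\oplus A')\begin{bmatrix}1\\1\end{bmatrix}.
\]
This proves the first claim. Now define the separated matrix
\[
T(v_0,\ldots,v_{m-1})=(C_mv_{m-1},\,C_1v_0-v_1,\,\ldots,\,C_{m-1}v_{m-2}-v_{m-1}).
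\]
The change of variables to $v_0$ and $u_k=C_kv_{k-1}-v_k$ is triangular and invertible, and $C_mv_{m-1}=Av_0-\sum_{k<m}C_m\cdots C_{k+1}u_k$. This gives $U$ and $V$. The entries of $U^{\pm1}$ and $V^{\pm1}$ are polynomials in those of the $C_k$.
\end{proof}

In a tracial von Neumann algebra, it follows that for small $\epsilon$
\begin{equation}\label{equiv}
F_A(\epsilon/C)\le F_T(\epsilon)\le F_A(C\epsilon),\qquad F_A(0)=F_T(0).
\end{equation}

\section{Small Singular Values for Freely Independent Random Variables}

In this section we state our technical result and derive from it Theorem \ref{main}(1)--(4), Theorem \ref{variables}, and Corollary \ref{groups}. Its proof is postponed to Section \ref{sec:proof}.

Let $\M$ be a von Neumann algebra with a faithful normal finite trace $\tau$, and let $\D$ be a finite-dimensional unital $*$-subalgebra. Let $\M_1,\ldots,\M_n\supseteq\D$ be von Neumann subalgebras that are free with amalgamation over $\D$. Let $T$ be a column with entries $T_j\in\M_j$. For a projection $e\in\D$ and $\delta\ge0$, put
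\[
D_\delta(e)=\tau(e)-\sum_{j=1}^n\rk_\delta(T_je).
\]
We call $e$ \emph{tight} if $D_0(e)=F_T(0)$. We call $T$ \emph{stable} if no projection other than $0$ and $1$ is tight.

\begin{thm}\label{tech}
With the above notation, the following hold.
\begin{enumerate}
\item $D_\delta(e)\le F_T(\sqrt n\,\delta)$ for all $e$ and all $\delta\ge0$. Conversely, for each $\delta\in(0,1)$ there is an $e$ with
\[
F_T(\delta^{2\dim\D+1})\le D_\delta(e)+C\delta,
\]
where $C$ depends only on $n$, $\tau(1)$, and a bound for the $\|T_j\|$.
\item Tight projections exist. Thus $F_T(0)=\max_eD_0(e)$.
\item If $T$ is stable, there is a $C$ such that, for all $\epsilon,\delta\in(0,1]$,
\[
\phi_T(\epsilon)\le\max\Big\{C\epsilon^2/\delta^2,\ \sum_{j=1}^n\phi_{T_j}(\delta)\Big\}.
\]
If in addition $1$ is not tight, then $\phi_T(\epsilon)\le C\epsilon^2$.
\item If $\mathcal C$ is a maximal chain of tight projections, there is a $K$ such that, for all small $\epsilon$,
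\[
N_T(\epsilon^K)\le\epsilon+2\sum_{e\in\mathcal C}\sum_{j=1}^nN_{T_je}(\epsilon).
\]
\end{enumerate}
\end{thm}

All of these quantities depend only on the $|T_j|$. The theorem therefore applies to any separated matrix with $r$ columns, with $\D=\mathcal M_r(\mathcal B)$.

\begin{proof}[Proof of Theorem \ref{main}, parts (1)--(4)]
Choose $T$ by Lemma \ref{linear}, let $\mathcal C$ be a maximal chain of tight projections, and put $B_j=\bigoplus_{e\in\mathcal C}T_je$. This is a matrix over $\A_j$. The first inequality in (1) follows from Theorem \ref{tech}(4) and \eqref{equiv}. For tight $e$, Theorem \ref{tech}(1) gives
\[
\sum_jN_{T_je}(\epsilon)=D_\epsilon(e)-D_0(e)\le N_T(\sqrt n\,\epsilon).
\]
Summing over the finite set $\mathcal C$ gives the second inequality.

By (1), the matrix $A$ is of determinant class, or has a positive Novikov--Shubin invariant, exactly when the same is true of all the $B_j$. This proves (2) and (3). Finally $F_A(0)=\rk(e)-\sum_j\rk(T_je)$ for tight $e$, which proves (4).
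\end{proof}

Combining this with Lemma \ref{single} gives the following result. It contains parts (1) and (2) of Theorem \ref{variables}.

\begin{cor}\label{normal}
Let $\A$ be the unital $*$-algebra generated by normal, freely independent variables with distributions $\mu_j$. The ranks of matrices over $\A$ generate the same group as the numbers $\mu_j(V)$, where $V\subseteq\C$ ranges over the real algebraic sets. All matrices over $\A$ are of determinant class if and only if every $\mu_j$ satisfies the condition in Lemma \ref{single}(2). They all have positive Novikov--Shubin invariants if and only if every $\mu_j$ satisfies the condition in Lemma \ref{single}(3).
\end{cor}

\begin{proof}[Proof of Corollary \ref{groups}]
We use all of Theorem \ref{main}; its part (5) is proved independently in Section \ref{sec:algebraic}. By induction it suffices to treat one edge. An amalgamated free product is covered directly.

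Let $G=\langle G_0,u\mid u^{-1}fu=\theta(f),\ f\in F\rangle$ be an HNN extension with $F$ finite, and let $w=\operatorname{diag}(1,u)$. The algebras $\mathcal M_2(\C G_0)$ and $w^*\mathcal M_2(\C F)w$ generate $\mathcal M_2(\C G)$ and contain $\mathcal B=\C F\oplus\C\theta(F)$. In terms of matrix units $e_{ik}$, the centred elements of the second algebra are spanned by the $fue_{12}$ and $u^{-1}fe_{21}$. In an alternating product of centred basis elements, $u^{-1}gu$ can therefore occur only with $g\notin F$, and $ugu^{-1}$ only with $g\notin\theta(F)$. By Britton's lemma the two algebras are free over $\mathcal B$ (compare \cite{Ue}). The three properties are unaffected by passing to $2\times2$ matrices, and they hold for $\C F$.
\end{proof}

For the optimal exponent we need to count the factors of a matrix over the free algebra $\mathcal P=\C\langle x_1,\ldots,x_n\rangle$. Write $X=(X_1,\ldots,X_n)$.

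\begin{lem}\label{count}
Let $P=P_1\cdots P_m$ be a product of square matrices over $\mathcal P$ such that $P(X)$ is injective. The number of factors that are not invertible over $\mathcal P$ is at most the sum of the degrees of the rows of $P$.
\end{lem}

\begin{proof}
By comparing ranks, every $P_i(X)$ is injective. For a square matrix $Q$ with $Q(X)$ injective, let $h(Q)$ be the least sum of the row degrees of $UQ$, over all $U$ invertible over $\mathcal P$. It suffices to show that if $S$ is square and $S(X)$ is injective, then $h(SQ)\ge h(Q)$, with equality only if $S$ is invertible. After multiplying by invertible matrices, we may assume that both $Q$ and $SQ$ attain their minima.

Cohn's weak algorithm \cite[Sections 2.4--2.5]{Co} states that if $\deg\sum c_kq_k<\max\deg(c_kq_k)$ in a free algebra, then the degree of some $q_k$ can be lowered by subtracting a left linear combination of the others. This applies to the rows $Q_k$ of $Q$, viewed as the elements $\sum_iQ_{ki}y_i$ with new variables $y_i$. By minimality, the $i$th row of $SQ$ therefore has degree $\max_k(\deg S_{ik}+\deg Q_k)$. Hence
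\[
h(SQ)\ge h(Q)+\sum_i\deg S_{i\pi(i)}
\]
for every permutation $\pi$ with all $S_{i\pi(i)}\ne0$. Such a $\pi$ exists by Hall's theorem, since $S(X)$ has full rank. After permuting rows we may take $\pi$ to be the identity.

If $h(SQ)=h(Q)$, every entry of $S$ that lies on a cycle of the directed graph of non-zero entries is constant. Ordering the strongly connected components makes $S$ block triangular with constant diagonal blocks. These blocks are invertible because $S(X)$ has full rank. Thus $S$ is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{variables}(3)]
We may take $t=0$. The $\mu_j$ have no atoms, so all ranks are integers by Corollary \ref{normal}. Choose a maximal set of columns of $A$ that is injective at $X$. By integrality it has the same rank as $A(X)$. Doing the same with its rows gives a square submatrix $A'$ such that $A'(X)$ is injective and has the rank of $A(X)$. Then $N_{A(X)}\le N_{A'(X)}$. Let $T$ be the square separated matrix obtained from $A'$ by Lemma \ref{linear}, applied in $\mathcal P$.

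We claim that any square separated $T$ with $T(X)$ injective is a product of square matrices $P$ over $\mathcal P$ with $F_{P(X)}(\epsilon)=O(\epsilon^\alpha)$. We argue by induction on the size. Note that $\rk(T_j(X_j)e)$ is the rank of $T_je$ over $\C(x_j)$.

Suppose some $e\ne0,1$ is tight. After a unitary change of columns, $e$ projects onto the first $k$ coordinates. Invertible row operations over $\C[x_j]$ leave $T_je$ with exactly $\rk(T_j(X_j)e)$ non-zero rows. These numbers add up to $k$. Thus $T$ becomes block triangular with square separated diagonal blocks $T'$ and $T''$, both injective at $X$. It is then a product of $1\oplus T''$, $T'\oplus1$, and invertible matrices, so the induction hypothesis applies.

Suppose instead that $T(X)$ is stable. Each $T_j$ has full row rank, so its Smith normal form gives $T_j=U_jS_jW_j$. Here $U_j$ is invertible, $S_j$ is square and diagonal with non-zero diagonal entries, and $W_j$ is right invertible over $\C[x_j]$. Hence $T=(\bigoplus_jU_jS_j)W$, where $W$ is the column of the $W_j$. The matrix $\bigoplus_jS_j$ is a product of an invertible constant matrix and diagonal matrices with one entry $x_j-a$ and all others $1$. These satisfy the required bound by hypothesis. The matrices $W(X)$ and $T(X)$ have the same function $D_0$, so $W(X)$ is stable and injective. Each $W_j(X_j)$ has closed range, so $\phi_{W_j(X_j)}(\delta)=O(\delta^2)$. Theorem \ref{tech}(3) with $\delta=\sqrt\epsilon$ now gives $F_{W(X)}(\epsilon)=O(\epsilon)$. This proves the claim.

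Thus $A'\oplus1$ is a product of such matrices $P$. By Lemma \ref{count}, at most $\ell d$ of them are not invertible over $\mathcal P$. The others satisfy $F_{P(X)}=0$ near zero. Lemma \ref{calculus}(1) then gives $N_{A'(X)}(c\epsilon^{\ell d})=O(\epsilon^\alpha)$ for some $c>0$, as required.

For optimality, let $X_1$ have density $\alpha x^{\alpha-1}$ on $(0,1)$. Put $A_{ik}=x_1^d$ if $i+k=\ell+1$, put $A_{ik}=1$ if $i+k=\ell$, and let the other entries vanish. This symmetric matrix has determinant $\pm x_1^{\ell d}$ and has rank $\ell-1$ at $x_1=0$. Its least singular value is therefore comparable to $|x_1|^{\ell d}$, and $N_{A(X)}(\epsilon)$ is comparable to $\epsilon^{\alpha/(\ell d)}$.
\end{proof}

The remaining parts require estimates that are uniform in $t$. These come from Theorem \ref{tech}(1) and standard facts about semialgebraic sets \cite[Chapter 2]{BCR}.

\begin{proof}[Proof of Theorem \ref{variables}, parts (4) and (5)]
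Let $I$ be a non-degenerate compact interval containing the supports of $\mu$ and of the $\mu_j$, and let $w_j=\nu_j(\R)$. Apply Lemma \ref{linear} to $A-t$, using a factorization whose last factor is $C_m=[\,1\ \ {-t}\,]$. This gives a separated matrix $T(t)$ with $r$ columns and blocks $T_j(x_j,t)$ that are polynomial in $t$. The estimate \eqref{equiv} holds uniformly for $t\in I$.

For a projection $e\in\mathcal M_r(\C)$, let $P_{j,k}(x,t,e)$ be the sum of the squared moduli of the $k\times k$ minors of $T_j(x,t)e$. Let $M_{j,k}(t,e)=\max_{x\in I}P_{j,k}(x,t,e)$. By \eqref{minors}, the function $D_0$ of $T(t)$ is
\begin{equation}\label{pattern}
\operatorname{Tr}(e)-\sum_ic_i\,1[h_i(t,e)>0].
\end{equation}
Here the $h_i$ are the functions $M_{j,k}$, with weights $c_i=w_j$, and the functions $P_{j,k}(a,\cdot,\cdot)$ for atoms $a$ of $\mu_j$, with weights $c_i=\mu_j(\{a\})$. They are continuous and semialgebraic. By Theorem \ref{tech}(2), the set $\Sigma$ of atoms of $\mu$ consists of those $t$ for which \eqref{pattern} is positive for some $e$. It is semialgebraic and countable, and hence finite.

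Apply the \L ojasiewicz inequality to each subfamily of the functions $h_i$ and $P_{j,k}$. We obtain an $m\in\mathbb N$ with the following property for all small $\eta>0$.
\begin{itemize}
\item[(L)] Within distance $\eta$ of any $(a,t,e)$ with $a,t\in I$, there is such a triple $(a',t',e')$ at which all the functions that are at most $\eta^m$ at $(a,t,e)$ vanish.
\end{itemize}
Note that $\operatorname{Tr}(e')=\operatorname{Tr}(e)$.

Let $m_0$ bound the degrees in $x$ of the $P_{j,k}$, and put $\delta=\eta^{m+m_0+1}$. Fix $t\in I$ and choose $e$ by Theorem \ref{tech}(1). Let $\Delta$ be the number obtained from \eqref{pattern} by replacing $h_i>0$ with $h_i>\eta^m$. Put
\[
Z_{j,k}=\{x\in I\mid P_{j,k}(x,t,e)\le\delta\}\quad\text{if }M_{j,k}(t,e)>\eta^m,
\]
and $Z_{j,k}=\emptyset$ otherwise. If $x\in I$ is at distance more than $\eta$ from every complex root of $P_{j,k}(\cdot,t,e)$, then $P_{j,k}(x,t,e)\ge(1+|I|/\eta)^{-m_0}M_{j,k}(t,e)$. Hence $Z_{j,k}$ is covered by $m_0$ intervals of length $2\eta$. For small $\eta$, the inequality $P_{j,k}>\delta$ forces the $k$th singular value to exceed $\delta$, by \eqref{minors}. So $D_\delta(e)\le\Delta+\sum\nu_j(Z_{j,k})$, and there is a $K\ge1$, independent of $t$, with
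\begin{equation}\label{local}
\ell\mu(B(t,\eta^K))\le\Delta+\sum_{j,k}\nu_j(Z_{j,k})+\eta .
\end{equation}
By (L) and Theorem \ref{tech}(2), we have $\Delta\le\ell\mu(\{t'\})$ for some $t'\in B(t,\eta)$.

Put $Q(\eta)=\eta+\sum_j\sup_a\nu_j(B(a,2\eta))$, which tends to zero with $\eta$. We have shown that $\nu(B(t,\eta^K))\le CQ(\eta)$ if $t\in\Sigma$ or $\operatorname{dist}(t,\Sigma)>\eta$. If $t$ is within $\eta^K/2$ of an atom, use this bound at that atom. Otherwise use it at $t$ with $\eta^K/2$ in place of $\eta$. This gives
\begin{equation}\label{uniform}
\sup_t\nu(B(t,\eta^{K^2+1}))\le CQ(\eta),
\end{equation}
which proves (4).

For (5), let $Y_j$ be the set of $(a,t)\in I^2$ such that $t$ is an atom of the distribution of $A$ when $\nu_j$ is replaced by a point mass $w_j$ at $a$. In \eqref{pattern} this replaces each $M_{j,k}$ by $P_{j,k}(a,\cdot,\cdot)$. So $Y_j$ is semialgebraic and has a finite fibre over each $a$. It is therefore a finite union of points, horizontal segments, and graphs of strictly monotone continuous semialgebraic functions $\psi$. Each $\psi$ extends to a semialgebraic homeomorphism of $\R$, and both $\psi$ and $\psi^{-1}$ are H\"older continuous on compact sets. Let $\Sigma'$ be the finite set consisting of $\Sigma$ and the $t$-coordinates of these points and segments. Let $\sigma$ be the sum of the measures $\psi_*\nu_j$ over all $j$ and all graphs in $Y_j$.

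Suppose $\operatorname{dist}(t,\Sigma')>\eta$. Then $\Delta\le0$, while $\Delta\ge-CQ(\eta)$ by \eqref{local}. Since $\Delta$ lies in a fixed finite set, $\Delta=0$ for small $\eta$. If the sum in \eqref{local} is non-zero, it is at most $C\nu_j(B(a,2\eta))$ for some $j,k$ with $w_j>0$ and some $a\in Z_{j,k}$. Apply (L) to $(a,t,e)$. At the new point $P_{j,k}$ vanishes, although $M_{j,k}(t,e)>\eta^m$. So the modified expression \eqref{pattern} is at least $\Delta+w_j>0$ there, and $(a',t')\in Y_j$. Since $t'\notin\Sigma'$, we have $t'=\psi(a')$ for one of the graphs. Consequently, for some $c\in(0,1)$ and in all cases,
\begin{equation}\label{dominate}
\nu(B(t,\eta^K))\le C\sigma(B(t,\eta^c))+\eta .
\end{equation}

Write $\Lambda_\nu(\rho)=(\nu\times\nu)(\{|s-t|\le\rho\})$. The logarithmic energy of $\nu$ is finite exactly when $\int_0^1\Lambda_\nu(\rho)\,d\rho/\rho<\infty$. Partitioning $\R$ into intervals of length $\rho$ gives
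\[
(\nu\times\sigma)(\{|s-t|\le\rho\})\le3\sqrt{\Lambda_\nu(\rho)\Lambda_\sigma(\rho)},
\]
and the same holds for any two finite measures. Each $\psi_*\nu_j$ has finite energy because $\psi^{-1}$ is H\"older continuous, and hence so does $\sigma$. Also $Q(\rho)^2\le C\rho^2+C\sum_j\Lambda_{\nu_j}(4\rho)$.

Now integrate \eqref{dominate} against $\nu$, and use \eqref{uniform} for the points within $\eta$ of $\Sigma'$. After decreasing $c$ we obtain, for all $\eta$ below some $\eta_0$,
\[
\Lambda_\nu(\eta^K)\le C\sqrt{\Lambda_\nu(\eta^c)\Lambda_\sigma(\eta^c)}+\eta+CQ(\eta^c)^2 .
\]
Integrate against $d\eta/\eta$ over $[\eta_1,\eta_0]$ and apply the Cauchy--Schwarz inequality. The finite number $J=\int_{\eta_1^K}^1\Lambda_\nu(\rho)\,d\rho/\rho$ then satisfies $J\le C\sqrt J+C$, with $C$ independent of $\eta_1$. Letting $\eta_1\to0$ proves (5).
\end{proof}

\section{Proof of Theorem \ref{tech}}\label{sec:proof}

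Let $E$ be the trace-preserving conditional expectation onto $\D$. For $s>0$ put
\[
H_j=T_j^*T_j,\qquad H=\sum_{j=1}^nH_j=T^*T,\qquad G=G(s)=E[(H+s)^{-1}].
\]
Then $s\|G\|\le1$ and $s\tau(G)=F_T(0)+\phi_T(\sqrt s)$.

Freeness enters only through Voiculescu's subordination theorem \cite{Vo00}. Let $E_j$ be the trace-preserving expectation onto $W^*(\D,H_j)$. The theorem states that for $\operatorname{Im}z>0$ there is an $\Omega_j(z)\in\D$ with $E_j[(H-z)^{-1}]=(H_j-\Omega_j(z))^{-1}$. Letting $z\to-s$ gives a self-adjoint $\omega_j\in\D$ such that
\[
R_j:=E_j[(H+s)^{-1}]=(H_j+\omega_j)^{-1},\qquad E[R_j]=G.
\]
Since $(H+s)^{-1}\le(H_j+s)^{-1}$, we have $\omega_j\ge s$. Then $R_j\le\omega_j^{-1}$, so
\begin{equation}\label{omega}
s\le\omega_j\le G^{-1}.
\end{equation}
Moreover $E[H_j(H+s)^{-1}]=E[H_jR_j]=1-\omega_jG$. Summing over $j$ gives
\begin{equation}\label{sum}
sG=1-\sum_{j=1}^nE[H_jR_j]=\sum_{j=1}^n\omega_jG-(n-1).
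\end{equation}

\begin{lem}\label{gap}
Let $e$ be a spectral projection of $G$, and let $\gamma=\|G^{-1}e\|\,(1+\|G(1-e)\|)$. Then for every $\delta>0$,
\[
s\tau(Ge)\le D_\delta(e)+C\sqrt\gamma/\delta,
\]
where $C$ depends only on $n$, $\tau(1)$, and a bound for the $\|T_j\|$.
\end{lem}

\begin{proof}
We may assume $e\ne0$. Fix $j$, and put $m=\tau(\omega_jGe)$ and $a=(e\omega_je)^{1/2}$. The element $a$ has an inverse $a^{-1}$ in $e\D e$, and $\|a\|^2\le\|G^{-1}e\|$ by \eqref{omega}. Define
\[
Y=aR_j^{1/2},\qquad V=R_j^{1/2}\omega_ja^{-1}.
\]
Since $\omega_jR_j\omega_j\le\omega_j$, the operator $V$ is a contraction. Since $e$ commutes with $G$,
\[
\|Y\|_2^2=\tau(e\omega_jeG)=m,\qquad \tau(YV)=\tau(eR_j\omega_j)=m.
\]
In particular $m\le\|Y\|_1$.

Next we show that $Y$ is close to an operator of small rank. Let $q=1_{(\delta,\infty)}(|T_je|)$, so that $q\le e$ and $\delta^2q\le eH_je$. Using $\|T_jR_j^{1/2}\|\le1$, we get
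\begin{align*}
\delta\|qR_j^{1/2}\|_2
&\le\|T_jR_j^{1/2}\|_2+\|T_j(1-e)R_j^{1/2}\|_2\\
&\le\tau(1)^{1/2}\big(1+\|T_j\|\,\|G(1-e)\|^{1/2}\big).
\end{align*}
Thus $Y'=aqR_j^{1/2}$ satisfies $\|Y'\|_1\le C\sqrt\gamma/\delta$. The range projection $p$ of $Y-Y'=a(e-q)R_j^{1/2}$ has trace at most $\tau(e-q)$, and $Y=pY+(1-p)Y'$. Therefore
\[
m\le\|Y\|_1\le\sqrt{\tau(p)m}+\|Y'\|_1\le\tfrac12\tau(e-q)+\tfrac12m+\|Y'\|_1 .
\]
Hence $\tau(\omega_jGe)\le\tau(e)-\rk_\delta(T_je)+2C\sqrt\gamma/\delta$. Summing over $j$ and using \eqref{sum} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}]
\emph{Part (1).} The projection $p=\bigwedge_j\big(e-1_{(\delta,\infty)}(|T_je|)\big)$ has trace at least $D_\delta(e)$ and satisfies $\|Tp\|\le\sqrt n\,\delta$. This gives the first inequality.

For the second, let $k=\dim\D$ and $s=\delta^{4k+1}$. One of the $k+1$ intervals $(\delta^{-4i},\delta^{-4i-4}]$, $0\le i\le k$, contains no eigenvalue of $G$. Let $e$ be the spectral projection of $G$ for the eigenvalues above this interval. Then $\gamma\le2\delta^4$ and $s\|G(1-e)\|\le\delta$. Lemma \ref{gap} gives $s\tau(G)\le D_\delta(e)+C\delta$. It remains to note that
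\[
F_T(\delta^{2k+1})\le(1+\delta)s\tau(G)\le s\tau(G)+\delta\tau(1).
\]

\emph{Part (2).} The element $G(s)$ increases as $s$ decreases to zero. If it stays bounded, then $F_T(0)=0$ and $0$ is tight. Otherwise $\|G(s)\|\to\infty$. In this case we claim that the support projection $e$ of any limit point $g$ of $G(s)/\|G(s)\|$ is tight. Note that $e\ne0$.

Let $G_k=G(s_k)$, where $s_k\to0$ and $G_k/\|G_k\|\to g$. Choose $\kappa>0$ below the least non-zero eigenvalue of $g$, and let $e_k=1_{(\kappa,\infty)}(G_k/\|G_k\|)$. Then $e_k\to e$ in norm and $\|G_k(1-e_k)\|=o(\|G_k\|)$. Hence the corresponding numbers $\gamma$ tend to zero, and $s_k\tau(G_ke_k)\to F_T(0)$. For fixed $\delta>0$ and large $k$, we have $\rk_\delta(T_je_k)\ge\rk_{2\delta}(T_je)$. So Lemma \ref{gap} gives $F_T(0)\le D_{2\delta}(e)$. Letting $\delta\to0$ and using part (1) proves the claim.

\emph{Part (3).} Put $s=\epsilon^2$. If $G$ stays bounded, then $\phi_T(\epsilon)\le s\tau(G)\le C\epsilon^2$. Otherwise the claim above and stability show that $1$ is tight and that every limit point of $G/\|G\|$ is invertible. Thus there is a $c>0$ with $G\ge c\|G\|$ for all $s\in(0,1]$.

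If $c\|G\|\le\delta^{-2}$, then $\phi_T(\epsilon)\le s\tau(G)\le C\epsilon^2/\delta^2$. If not, \eqref{omega} gives $\omega_j\le\delta^2$, and so
\[
\tau(H_jR_j)\ge\tau\big(H_j(H_j+\delta^2)^{-1}\big)=\rk(T_j)-\phi_{T_j}(\delta).
\]
By \eqref{sum}, $s\tau(G)\le D_0(1)+\sum_j\phi_{T_j}(\delta)$. Subtracting $F_T(0)=D_0(1)$ gives the result.

\emph{Part (4).} Write $\mathcal C\cup\{0,1\}$ as $0=e_0<e_1<\cdots<e_L=1$, and put $p_i=e_i-e_{i-1}$. Let $q_{j,i}\in\M_j$ be the range projection of $T_je_i$. Define
\[
T_j^{(i)}=(q_{j,i}-q_{j,i-1})T_je_i=(q_{j,i}-q_{j,i-1})T_jp_i,
\]
and let $T^{(i)}$ be the column with these entries. With respect to the projections $p_i$ and $\bigoplus_j(q_{j,i}-q_{j,i-1})$, the operator $T$ is block upper triangular with diagonal blocks $T^{(i)}$.

The operators $|T_j^{(i)}|$ lie in the algebras $p_i\M_jp_i$, which are free over $p_i\D p_i$. So parts (2) and (3) apply to $T^{(i)}$ in $p_i\M p_i$. For a projection $e\le p_i$ in $\D$, we have
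\[
\rk(T_j^{(i)}e)=\rk(T_j(e_{i-1}+e))-\rk(T_je_{i-1}).
\]
The function $D_0$ of $T^{(i)}$ is therefore
\[
D_0^{(i)}(e)=D_0(e_{i-1}+e)-D_0(e_{i-1}).
\]
At least one of $e_{i-1}$ and $e_i$ is tight. Hence $e$ is tight for $T^{(i)}$ exactly when $e_{i-1}+e$ is tight for $T$. By the maximality of $\mathcal C$, each $T^{(i)}$ is stable.

Furthermore, the kernel of $T^{(i)}$ in $p_i$ has trace $F_T(0)-D_0(e_{i-1})$. This equals $F_T(0)$ for $i=1$ and zero for $i>1$. Thus $\rk(T)=\sum_i\rk(T^{(i)})$. Repeated use of Lemma \ref{calculus}(3) now gives a $c>0$ with
\[
N_T(c\epsilon^{4L})\le\sum_{i=1}^LN_{T^{(i)}}(\epsilon^4).
\]
If $e_i\notin\mathcal C$, then $p_i$ is not tight for $T^{(i)}$, and the $i$th term is $O(\epsilon^8)$ by part (3). If $e_i\in\mathcal C$, apply part (3) with $\delta=\epsilon^2$, then \eqref{smooth}, and then Lemma \ref{calculus}(2). This gives
\[
N_{T^{(i)}}(\epsilon^4)\le C\epsilon^2+2\sum_jN_{T_j^{(i)}}(\epsilon)\le C\epsilon^2+2\sum_jN_{T_je_i}(\epsilon).
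\]
So part (4) holds with $K=4L+1$.
\end{proof}

\section{Algebraic Cauchy Transforms over Free Products}\label{sec:algebraic}

In this section we prove part (5) of Theorem \ref{main}. A holomorphic germ in several variables is called algebraic if each of its coordinates is algebraic over the field of rational functions. We use the standard facts that such germs are closed under sums, products, composition, and local inversion (see \cite[Chapter 8]{BCR}).

Let $\D=\mathcal M_r(\mathcal B)$, and let $E$ be the trace-preserving expectation onto $\D$. For $Z\in\mathcal M_r(\A)$ and $b\in\D$ near zero, define
\[
g_Z(b)=E[b(1-Zb)^{-1}],\qquad h_Z(b)=\tau((1-Zb)^{-1}).
\]

\begin{lem}\label{matricial}
Suppose every self-adjoint matrix over $\A_j$ has an algebraic Cauchy transform. Then $g_Z$ is algebraic for every self-adjoint $Z\in\mathcal M_r(\A_j)$.
\end{lem}

\begin{proof}
For $b>0$, the function $z\mapsto h_Z(zb)$ is the moment series of the self-adjoint matrix $b^{1/2}Zb^{1/2}$, so it is algebraic. Let $V_N$ be the set of $b\in\D$ for which the power series $z^ih_Z(zb)^k$, $0\le i,k\le N$, are linearly dependent. Their coefficients are polynomials in $b$, so $V_N$ is an algebraic set. Countably many proper algebraic subsets cannot cover the positive cone of $\D$. Hence $V_N=\D$ for some $N$.

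These series are then linearly dependent over the rational functions of $b$. Thus $P(b,z,h_Z(zb))=0$ for some non-zero polynomial $P$. Fixing a small $z\ne0$ with $P(\cdot,z,\cdot)\ne0$ shows that $h_Z$ is algebraic.

For self-adjoint $c\in\D$, and for $a\in\D$ near a large multiple of the identity, we have $h_{Z+c}((a+c)^{-1})=\tau((a+c)(a-Z)^{-1})$. Therefore
\[
\tau(c\,g_Z(a^{-1}))=h_{Z+c}((a+c)^{-1})-h_Z(a^{-1}).
\]
So each coordinate of $g_Z$ satisfies a non-trivial polynomial equation on an open subset of a ball about zero, and hence on the whole ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(5)]
Suppose the property holds for every $\A_j$. Let $Z=\sum_jZ_j$ with $Z_j\in\mathcal M_r(\A_j)$ self-adjoint. The germs $g_Z$ and $g_{Z_j}$ have the identity as derivative at zero. Let $k$ and $k_j$ be their local inverses. Additivity of the $\D$-valued $R$-transform \cite{Vo95} states that
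\[
k(w)^{-1}-w^{-1}=\sum_{j=1}^n\big(k_j(w)^{-1}-w^{-1}\big)
\]
for small invertible $w\in\D$, where the inverses are taken in the algebra $\D$. By Lemma \ref{matricial} the $k_j$ are algebraic. Hence so are $k$ and $g_Z$.

Now let $A$ be a self-adjoint matrix over $\A$, and write $A=C_m\cdots C_1$ as in Lemma \ref{linear}. Let $W$ be the cyclic block matrix with blocks $C_1,\ldots,C_m$. It is a sum of matrices over the $\A_j$. We have $\tau(W^{mi})=m\tau(A^i)$ for $i\ge1$, and the other positive powers of $W$ have trace zero. Take
\[
Z=\begin{bmatrix}0&W\\W^*&0\end{bmatrix},\qquad b=\begin{bmatrix}0&0\\z&0\end{bmatrix}.
\]
The lower left block of $g_Z(b)$ has trace $z\,\tau((1-zW)^{-1})$, which is therefore algebraic in $z$. It follows that $\sum_i\tau(A^i)z^{mi}$ is algebraic. Hence the moment series and the Cauchy transform of $A$ are algebraic. The converse holds because $\A_j\subseteq\A$.
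\end{proof}

\begin{thebibliography}{99}

\bibitem{An} G.~W. Anderson, \emph{Preservation of algebraicity in free probability}, arXiv:1406.6664.

\bibitem{ACSY} O.~Arizmendi, G.~C\'ebron, R.~Speicher, and S.~Yin, \emph{Universality of free random variables: atoms for non-commutative rational functions}, arXiv:2107.11507.

\bibitem{BM} M.~Banna and T.~Mai, \emph{H\"older continuity of cumulative distribution functions for noncommutative polynomials under finite free Fisher information}, arXiv:1809.11153.

\bibitem{BBL} S.~Belinschi, H.~Bercovici, and W.~Liu, \emph{The atoms of the free additive convolution of two operator-valued distributions}, arXiv:1903.09002.

\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{CS} I.~Charlesworth and D.~Shlyakhtenko, \emph{Regularity of polynomials in free variables}, arXiv:1408.0580.

\bibitem{Co} P.~M. Cohn, \emph{Free Ideal Rings and Localization in General Rings}, Cambridge University Press, 2006.

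\bibitem{FR} M.~Fortin and C.~Reutenauer, \emph{Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank}, S\'em. Lothar. Combin. \textbf{52} (2004).

\bibitem{Ki} A.~D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994), 515--530.

\bibitem{KV} M.~Kotowski and B.~Vir\'ag, \emph{Dyson's spike for random Schroedinger operators and Novikov--Shubin invariants of groups}, Comm. Math. Phys. \textbf{352} (2017), 905--933.

\bibitem{Lu} W.~L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

\bibitem{MSY} T.~Mai, R.~Speicher, and S.~Yin, \emph{The free field: zero divisors, Atiyah property and realizations via unbounded operators}, arXiv:1805.04150.

\bibitem{SP} P.~S\'anchez-Peralta, \emph{Universal localization, Atiyah conjectures and graphs of groups}, Geom. Funct. Anal. \textbf{35} (2025).

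\bibitem{Sa} R.~Sauer, \emph{Power series over the group ring of a free group and applications to Novikov--Shubin invariants}, High-Dimensional Manifold Topology, World Scientific, 2003, 449--468.

\bibitem{SS} D.~Shlyakhtenko and P.~Skoufranis, \emph{Freely independent random variables with non-atomic distributions}, Trans. Amer. Math. Soc. \textbf{367} (2015), 6267--6291; arXiv:1305.1920.

\bibitem{Ue} Y.~Ueda, \emph{Remarks on HNN extensions in operator algebras}, Illinois J. Math. \textbf{52} (2008), 705--725.

\bibitem{Vo95} D.~Voiculescu, \emph{Operations on certain non-commutative operator-valued random variables}, Ast\'erisque \textbf{232} (1995), 243--275.

\bibitem{Vo00} D.~Voiculescu, \emph{The coalgebra of the free difference quotient and free probability}, Internat. Math. Res. Notices (2000), no.~2, 79--106.

\bibitem{GG} \emph{The strong Atiyah conjecture for graphs of groups with arbitrary edge groups}, preprint, arXiv:2612.50377.

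\end{thebibliography}

\end{document}
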